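# The diameter of a random hyperbolic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Weil–Petersson random closed hyperbolic surface of genus $g$. We prove that
$$\operatorname{diam}X=\log g+\log\log g+\log\max\Big\{8,\ \frac{2\pi}{\arctan\sinh(\operatorname{sys}X/2)}\Big\}+o(1)$$
in probability. The centered diameter therefore has an explicit limit law, with an atom at $\log 8$. The previous bounds were $\log g$ from below and $(2+o(1))\log g$ from above. The result also improves the best known upper bound for the minimal diameter in genus $g$. The proof is a switching argument on moduli space. We create and destroy geodesic arcs between given points by twisting along simple closed geodesics of length about $2\log^2g$.

## 1. Introduction

Sample $X$ from the moduli space $\mathcal M_g$ with the Weil–Petersson probability measure. We write "whp" for "with probability tending to one as $g\to\infty$".

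Limit laws are known for the systole of $X$ (Mirzakhani–Petri [MP]) and for its non-simple systole (Huang [Hu], after He–Shen–Wu–Xue [HSWX]). These lengths are realized in subsurfaces of bounded topology, and their laws follow from moments of fixed order. The diameter is a global quantity, and much less has been known about it.

**Previous results.** An area comparison gives $\operatorname{diam}X\ge\log g$ for every surface. Mirzakhani [Mi2] proved that $\operatorname{diam}X\le40\log g$ whp. Using an observation of Magee that relates the diameter to the spectral gap, Wu and Xue [WX] obtained $(4+\varepsilon)\log g$. The near-optimal spectral gap of Anantharaman and Monk [AM] (see also [HMT]) gives $(2+\varepsilon)\log g$, which is the limit of that argument. For Brooks–Makover random surfaces the constant $2$ is sharp [BCP2]. To my knowledge, even the leading constant was open in the Weil–Petersson model.

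For the smallest diameter in genus $g$, Budzinski, Curien and Petri [BCP1] proved the asymptotic $(1+o(1))\log g$ by a special construction. The best upper bound so far is $\log g+25\log\log g+O(1)$, due to Mathien and Petri [MaP].

**New results.** Put
$$\omega(t)=\tfrac2\pi\arctan\sinh t=\tfrac2\pi\arcsin\tanh t .$$

**Theorem A.** *As $g\to\infty$,*
$$\operatorname{diam}X-\log g-\log\log g-\log\max\Big\{8,\frac4{\omega(\operatorname{sys}X/2)}\Big\}\longrightarrow0$$
*in probability. Consequently $\mathbb P(\operatorname{diam}X\le\log g+\log\log g+s)$ tends to $0$ if $s<\log 8$, and to*
$$\exp\Big(-\int_0^{\ell(s)}\frac{\cosh t-1}{t}\,dt\Big),\qquad \ell(s)=2\operatorname{arcsinh}\tan(2\pi e^{-s}),$$
*if $s>\log8$.*

The atom at $\log8$ has mass about $0.41$. It comes from the surfaces with systole at least $2\operatorname{arcsinh}1$. Since this mass is positive, we obtain:

**Corollary B.** $\displaystyle\min_{X\in\mathcal M_g}\operatorname{diam}X\le\log g+\log\log g+\log8+o(1)$.

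We also determine typical distances and typical covering radii.

**Theorem C.** *(i) For fixed $s\in\mathbb R$, the proportion of pairs $(x,y)\in X^2$ with $d(x,y)>\log g+s$ tends to $\exp(-e^s/4)$ in probability.*

*(ii) If $x$ is a uniform point of $X$, then $\max_y d(x,y)-\log g-\log\log g\to\log4$ in probability.*

**Idea of the proof.** The mean number of geodesic arcs of length at most $L$ between two points is $\lambda\approx e^L/4g$. At a point $x$, only a fraction $\omega(\operatorname{inj}x)$ of the directions can start a long minimizing arc. We show that $d(x,y)>L$ has probability
$$(1+o(1))\exp\big(-\lambda\,\omega(\operatorname{inj}x)\,\omega(\operatorname{inj}y)\big),$$
even when this is as small as $g^{-2}$. The precise statements are Propositions 7.1 and 7.2. Pairs of ordinary points give the threshold $\lambda=2\log g$. Pairs with one point on the systole give the threshold $\lambda\,\omega(\operatorname{sys}X/2)=\log g$.

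To prove the estimate, we compare surfaces having no arc of length at most $L$ from $x$ to $y$ with surfaces having $k$ of them. Take two arcs from $x$ to $y$ that make small angles at both ends. Usually they close up to a simple geodesic with a wide collar. Twisting along it shortens one arc, lengthens the other, and preserves Weil–Petersson volume. We count these moves in both directions.

The scheme is modeled on switchings for random regular graphs [MWW], and Theorem A is an analogue of the theorem of Bollobás and Fernandez de la Vega [BF]. The only spectral input is Mirzakhani's uniform gap.

## 2. Conventions and quoted results

Put $H=\log g$ and $V=4\pi(g-1)=\operatorname{area}X$. The genus is always large. Tildes denote lifts to $\mathbb H^2$, on which $\pi_1X$ acts by deck transformations.

An *arc* is a unit-speed geodesic segment, not necessarily simple or minimizing. Arcs from $x$ to $y$ correspond to homotopy classes of paths. The *directions* of an arc are its initial direction at $x$ and the initial direction of its reverse at $y$. We use standard hyperbolic trigonometry and the collar lemma [Bu], together with four known results.

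**(I1) Twists.** Let $\Gamma$ range over ordered $k$-tuples of disjoint oriented simple closed geodesics. Let $\operatorname{tw}^\tau_\Gamma X$ be obtained by sliding the left side of each curve forward by $\tau$. For every nonnegative Borel function $F$ of the isometry class of $(X,\Gamma)$,
$$\mathbb E\sum_\Gamma F(\operatorname{tw}_\Gamma^\tau X,\Gamma)=\mathbb E\sum_\Gamma F(X,\Gamma).$$
Indeed, the sum over one mapping class orbit unfolds to an integral over Teichmüller space modulo the stabilizer of $\Gamma$ [Mi1]. The twist acts on this quotient, and it preserves volume by Wolpert's formula [Wo].

**(I2) First moments.** Fix $m\ge1$. The expected number of embedded connected subsurfaces with Euler characteristic $-m$ and geodesic boundary of total length at most $\ell$ is at most $C_m(1+\ell)^{C_m}e^{\ell/2}g^{-m}$. For $j=1,2$, the expected number of $j$-tuples of disjoint simple closed geodesics, each of length at most $\ell$, is at most $C(\ell^2e^\ell)^j$.

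These bounds follow from Mirzakhani's integration formula [Mi1] in the usual way. The volumes $\mathrm{Vol}_{h,n}(\mathbf x)$ are polynomials, and they are at most $e^{\sum x_i/2}\mathrm{Vol}_{h,n}(0)$ [Mi2]. Use the first fact for the small subsurface and the second for all other pieces.

It remains to sum over the genera of $q$ pieces with total Euler characteristic $-(2g-2-m)$, where $m=0$ for the second bound. We follow [Hu, Lemma A.1]. By [MZ], $\mathrm{Vol}_{h,n}(0)\asymp_n(4\pi^2)^dd!/\sqrt{d+1}$ with $d=2h-3+n$. Also $\sum_{d_1+\dots+d_q=D}\prod d_i!\le3^{q-1}D!$. Taking $D=2g-2-m-q$ shows that the sum is $O(g^{-m}\mathrm{Vol}_{g,0})$.

**(I3) Gap and systole.** There is $\kappa>0$ such that $\lambda_1(X)\ge\kappa$ whp [Mi2]. For fixed $\ell>0$, we have $\mathbb P(\operatorname{sys}X>\ell)\to\exp(-\int_0^\ell\frac{\cosh t-1}{t}dt)$ [MP].

**(I4) Uniform mixing** ([Ra]; see [Ma] for explicit constants). For each $\kappa>0$ there are $C,c>0$ with the following property. If $\lambda_1(X)\ge\kappa$ and $f_1,f_2$ are smooth functions of mean zero on $T^1X$, then the geodesic flow satisfies
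$$|\langle f_1,f_2\circ\phi_t\rangle|\le Ce^{-ct}\|f_1\|_*\|f_2\|_*\qquad(t\ge1).$$
Here $\|f\|_*=\sum_{j\le3}\|\partial_\theta^jf\|_{L^2}$, and $\partial_\theta$ generates the rotation of the fibers.

## 3. Good surfaces

Let $\operatorname{Th}X=\{z:\operatorname{inj}z\le H/100\}$. Given $\kappa\in(0,1/4]$ and a function $Q=Q(g)=g^{o(1)}$, let $\mathcal G=\mathcal G(\kappa,Q)$ be the set of surfaces with the following properties. We call them *good*.

* **(G1)** $\lambda_1(X)\ge\kappa$.
* **(G2)** Any two points, equal or not, are joined by at most $Q$ arcs of length at most $H$.
* **(G3)** $\operatorname{Th}X$ is covered by $Qg^{1/20}$ unit balls.

Property (G2) implies $\operatorname{sys}X\ge1/Q$. For $t\ge u\ge2$, a ball of radius $t$ in $\mathbb H^2$ is covered by $O(e^{t-u})$ balls of radius $u$. So (G2) also gives, for all $t$ and all $z,z'$,
$$\#\{\text{arcs from $z$ to $z'$ of length}\le t\}\le CQ(1+e^t/g).\tag{3.1}$$

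**Proposition 3.1.** *(a) Whp any two loops of length at most $H/4$ with a common base point commute in $\pi_1X$.*

*(b) For suitable $\kappa$ and $Q$, whp $X$ is good.*

*(c) For fixed $b$, the area $\mathcal V_b$ of $\{\operatorname{inj}\le b\}$ satisfies $\mathbb E\mathcal V_b^2=O_b(1)$.*

Part (a) is a form of the tangle-free property of Monk and Thomas [MT]. The main point is (G2), which reaches the full length $\log g$.

*Proof.* For (a) and (b) we may assume $\operatorname{sys}X\ge1/H$, by (I3).

*Step 1: graphs.* Let $G\subset X$ be a finite connected graph with geodesic edges. Let $\Sigma(G)$ be a regular neighborhood of $G$ together with all complementary discs and annuli. We need three facts.

* Adding an edge increases $-\chi(\Sigma(G))$ by at most one, because the number of complementary discs does not decrease.
* If $G\subset G'$, we may take $\Sigma(G)\subset\Sigma(G')$. No component of the difference is a disc, or an annulus with both ends on $\Sigma(G)$. So either $-\chi$ increases strictly or the inclusion is a homotopy equivalence.
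* If $0<-\chi(\Sigma(G))<2g-2$, the boundary curves are essential and pairwise non-isotopic. Then $\Sigma(G)$ is isotopic to a subsurface with geodesic boundary of length at most twice the length of $G$.

For each fixed $m\ge1$, it follows that whp
$$\text{every such $G$ of length at most $(m-\tfrac12)H$ has }-\chi(\Sigma(G))<m.\tag{3.2}$$
Indeed, by the first fact a counterexample has a connected subgraph with $-\chi(\Sigma)=m$. By the third fact and (I2), this has probability at most $H^{O_m(1)}g^{-1/2}$. The case $m=1$ proves (a).

Commuting elements of $\pi_1X$ lie in a cyclic group. So (a) and the systole bound give:
$$\text{any two points are joined by at most $H^2$ arcs of length at most $H/8$.}\tag{3.3}$$

*Step 2: property (G2).* Fix $\varepsilon>0$, and choose $m$ with $(m+2)(1-\varepsilon)\le m-\frac12$. Let $\mathcal A$ be the set of arcs from $z$ to $z'$ of length at most $(1-\varepsilon)H$. Suppose $|\mathcal A|\ge2$.

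Choose $\alpha_1,\alpha_2,\ldots\in\mathcal A$ successively, with $\alpha_{i+1}$ not homotopic rel endpoints into $\Sigma_i=\Sigma(\alpha_1\cup\dots\cup\alpha_i)$. Then $-\chi(\Sigma_i)\ge i-2$. By (3.2) the process stops at some $i\le m+1$, with $-\chi(\Sigma_i)<m$. All arcs of $\mathcal A$ are then homotopic into $\Sigma_i$.

Let $\Delta=\pi_1(\Sigma_i,z)$, and let $\mathcal C\subset\mathbb H^2$ be the convex hull of its limit set. The image of $\mathcal C$ in $X$ is either a closed geodesic of length $O_m(H)$, or a subsurface of area $O_m(1)$ and boundary length $O_m(H)$. Its unit neighborhood has area $O_m(H)$. By the systole bound, it is covered by $O_m(H^3)$ unit balls.

The lifts from $\tilde z$ of the arcs in $\mathcal A$ end in one orbit $\Delta\tilde z'$, where $d(\tilde z,\tilde z')\le H$. Some nontrivial element of $\Delta$ moves $\tilde z$ by at most $2H$. Its axis lies in $\mathcal C$, so $\tilde z$ and $\tilde z'$ are within $O(H)$ of $\mathcal C$. Quadrilaterals in $\mathbb H^2$ are uniformly thin. Hence each lifted arc stays within $O(1)$ of the union of $\mathcal C$ and the perpendiculars from its two endpoints to $\mathcal C$.

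Thus all arcs of $\mathcal A$ stay within $O(1)$ of one set of $O_m(H^3)$ points of $X$. Cut each arc into ten equal pieces, and move the nine cut points to this set. By (3.3), $|\mathcal A|=O_m((H^3)^9(H^2)^{10})$.

By the covering remark before (3.1), whp any two points are joined by $O_m(g^\varepsilon H^{47})$ arcs of length at most $H$. Letting $\varepsilon\to0$ slowly gives (G2) for some $Q=g^{o(1)}$.

*Step 3: thin parts.* A shortest essential loop at a point is simple. So $\{\operatorname{inj}\le b\}$ is covered by tubes around the simple closed geodesics of length $\ell\le2b$, where the radius $d$ of a tube satisfies $\cosh d\,\sinh(\ell/2)=\sinh b$. Each tube has area at most $2\ell\sinh d\le4\sinh b$.

For $b=H/100$, whp there are at most $H^3g^{1/50}$ tubes, by (I2). Each is covered by $O(H^2g^{1/100})$ unit balls. This gives (G3), and (I3) gives (G1).

For fixed $b$, take a maximal disjoint family of simple closed geodesics of length at most $2b$, and let $N$ be its size. Any other such geodesic crosses a member. By the collar lemma its length is bounded below, so its tube lies within $O_b(1)$ of that member. Hence $\mathcal V_b=O_b(N)$. Finally $\mathbb EN^2=O_b(1)$ by (I2). ∎

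## 4. Arcs on a good surface

Fix $\kappa$, $Q$ and a constant $0<\eta\le10^{-4}$. Let $L$ be any number such that
$$\lambda:=\pi e^L/V\in[H^{-1},H^2].$$
Thus $L=H+O(\log H)$. Set
$$w=\eta H,\quad r=40w,\quad\rho=\tfrac L2-w,\quad R_0=\rho+3w,\quad\sigma=e^{-\rho},\quad\delta=e^{-w/2},\quad T=H^2 .$$
We write $A\lessapprox B$ for $A\le g^{o(1)}B$. This notation absorbs powers of $H$ and $Q$. In Sections 4–7, all error terms depend only on $\kappa,Q,\eta$. In Sections 4–6, $X$ is a fixed good surface.

**Lemma 4.1.** *Let $I,J$ be intervals of directions at $x,y\in X$, and let $T/2\le a\le b$. The number of arcs from $x$ to $y$ with directions in $I\times J$ and length in $[a,b]$ is*
$$\frac{|I||J|}{4\pi V}(e^b-e^a)+O(g^{-10}e^b).$$

*Proof.* We use the method of Margulis and Eskin–McMullen [EM]. Choose frames $u_x,u_y\in\mathrm{PSL}_2\mathbb R$ above $x,y$. Arcs correspond to elements of $\Omega=u_x^{-1}(\pi_1X)u_y$, and their directions and lengths are the Cartan coordinates $(\theta,t,\varphi)$. The Haar measure $\frac1{2\pi}\sinh t\,d\theta\,dt\,d\varphi$ gives $T^1X$ mass $V$. We must count the points of $\Omega$ in a coordinate box $\mathcal B$.

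Put $\epsilon=g^{-20}$. For $t\ge1$, multiplying on either side by an element within $\epsilon$ of the identity changes the Cartan coordinates by $O(\epsilon)$. Let $\mathcal B^\pm$ be the box enlarged or shrunk by this amount. Their volumes differ by $O(\epsilon e^b)$.

Let $\Psi_x,\Psi_y\ge0$ be bump functions on $T^1X$ of integral one, supported within $\epsilon$ of the two frames. Since $\operatorname{sys}X\ge1/Q$, we can take their norms $\|\cdot\|_*$ to be $g^{O(1)}$. Put $M(h)=\int\Psi_x(u)\Psi_y(uh)\,du$. Unfolding gives
$$\int_{\mathcal B^-}M\le|\Omega\cap\mathcal B|\le\int_{\mathcal B^+}M .$$
The norm $\|\cdot\|_*$ is rotation invariant. So on $\mathcal B^+$, (I4) gives $M=V^{-1}+O(g^{O(1)}e^{-cT/3})=V^{-1}+O(g^{-20})$. The lemma follows. ∎

In the next two lemmas, $\mathcal O\subset\mathbb H^2$ is any set of lifts of a single point of $X$, and $R\ge0$.

**Lemma 4.2.** *Let $0\le a\le b$. Let $\theta$ be uniform in an interval $I$ of directions at $\tilde x$ with $|I|\asymp e^{-a}$. Fix $\theta_0\in I$ and put $\tilde z=\exp_{\tilde x}(a\theta_0)$. Then*
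$$\mathbb P\big(d(\exp_{\tilde x}(b\theta),\mathcal O)\le R\big)\lessapprox e^{(R-(b-a)-d(\tilde z,\mathcal O))/2}+e^R/g .$$

*Proof.* Put $v=b-a$. All the points $\exp_{\tilde x}(b\theta)$ lie in $B(\tilde z,v+O(1))$. Let $o\in\mathcal O$ be at distance $d$ from $\tilde z$. It contributes only if $d\le v+R+O(1)$.

By Gromov's four-point inequality, $B(\tilde z,v+O(1))\cap B(o,R)$ has diameter at most $D=v+R-d+O(1)$. Two points within distance $D$ on a circle of radius $b$ subtend an angle $O(e^{D/2-b})$. So $o$ contributes probability $O(e^{(R-v-d)/2})$. Now sum over $o$ using (3.1). ∎

Let $0\le a\le H$. A random arc from $x$ to $y$ is *$a$-spread* if there are $S\in[T,3T]$ and intervals $I,J$ of length $\asymp e^{-a}$ such that:

* its directions lie in $I\times J$ and its length lies in $[S-H,S]$;
* each individual arc has probability $\lessapprox ge^{2a-S}$.

The reverse of an $a$-spread arc is $a$-spread.

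**Lemma 4.3.** *Let $\beta$ be $a$-spread and let $0\le v\le H$. Lift $\beta$ from $\tilde x$, and define $\tilde z$ as in Lemma 4.2.*

*(a) Let $s,s'\ge a$ with $s+s'\le0.9S$. If $I'\subset I$ and $J'\subset J$ are intervals of lengths $\asymp e^{-s}$ and $\asymp e^{-s'}$, the directions lie in $I'\times J'$ with probability $\lessapprox|I'||J'|/(|I||J|)$.*

*(b) $\mathbb P\big(d(\tilde\beta[a+v,0.7S],\mathcal O)\le R\big)\lessapprox e^{(R-v-d(\tilde z,\mathcal O))/2}+e^R/g$.*

*(c) Consider pairs of times that are at least $v$ apart, with both at least $a$ from the ends of $\beta$ and one at least $a+v$ from the ends. The probability that some such pair gives two points within distance $R$ in $X$ is $\lessapprox e^{(R-v)/2}+e^R/g$.*

*Proof.* (a) As the directions vary in $I'\times J'$, the first $s$ and last $s'$ units of the arc move by $O(1)$. So the arc is determined by a homotopy class of paths of length at most $S-s-s'+O(1)$ between two fixed points. By (3.1) there are $\lessapprox e^{S-s-s'}/g$ of these. This proves (a).

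By (a), we may replace these two end pieces by independent rays with uniform directions in $I$ and $J$. The cost is a factor $g^{o(1)}$ and an increase of $R$ by $O(1)$. At the same cost we may fix the times, by a union bound over times at unit spacing.

(b) Take $(s,s')=(0.7S,a)$ and apply Lemma 4.2.

(c) Suppose both times $b<b'$ lie in the first $0.7S$ units. Condition on an interval of length $\asymp e^{-b}$ containing the direction. This fixes the first point up to $O(1)$, and Lemma 4.2 applies to the second. The last $0.7S$ units are symmetric.

In the remaining case, one time lies in the first $0.3S$ units and the other in the last $0.3S$. Take $s=s'=0.3S$. Apply Lemma 4.2 to the ray carrying the time at least $a+v$ from the ends, conditionally on the other ray. ∎

## 5. Switches

### 5.1 Cells and connections

For $p\in X$ define the convex *cell*
$$D(\tilde p)=\{z\in\mathbb H^2:\ d(z,\tilde p)\le R_0,\ \ d(z,\tilde p)\le d(z,h\tilde p)\text{ whenever }d(\tilde p,h\tilde p)\le r\},$$
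where $h$ ranges over $\pi_1X$. A point within $R_0$ of the lifts of $p$ lies in the cell of a nearest lift.

Let $U_p$ be the set of directions $\theta$ with $\exp_{\tilde p}(R_0\theta)\in D(\tilde p)$. It depends only on the lengths and directions of the geodesic loops at $p$ of length at most $r$. An arc from $x$ to $y$ is *reduced* if its directions lie in $U_x\times U_y$. Every minimizing arc of length at least $R_0$ is reduced.

Call $p$ *tame* if its loops of length at most $r$ commute. For any $p$, put
$$W(p)=\frac2\pi\arcsin\frac{\tanh\operatorname{inj}p}{\tanh R_0}\quad\text{if }\operatorname{inj}p\le r/2,\qquad W(p)=1\quad\text{otherwise}.$$
Then
$$\omega(\operatorname{inj}p)\le W(p)\le\omega(\operatorname{inj}p)+O(e^{-r/2}),\qquad W(p)\ge g^{-o(1)}.\tag{5.1}$$

If $p$ is tame, then $U_p$ is a union of at most two intervals, and $|U_p|=2\pi W(p)$. This is clear if $\operatorname{inj}p>r/2$. Otherwise the relevant $h$ are powers of one element, and their bisectors are perpendicular to its axis. Only the two nearest bisectors matter. They are at distance $\operatorname{inj}p$ from $\tilde p$, and they remove disjoint intervals of half-width $\arccos(\tanh\operatorname{inj}p/\tanh R_0)$.

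A *configuration* $(X,\mathbf x)$ is a good surface with $n\le4$ marked points $x_1,\dots,x_n$ that are tame and pairwise more than $r$ apart. Fix a nonempty set $E$ of pairs $(i,j)$ with $i<j$. An *$E$-arc* is an arc from $x_i$ to $x_j$ with $(i,j)\in E$. A *connection* is a reduced $E$-arc of length at most $L$. Put
$$\Lambda=\lambda\sum_{(i,j)\in E}W(x_i)W(x_j)\le6H^2.$$

### 5.2 The geometry of a switch

The *core* of an arc $\alpha$ of length $t>2\rho$ is $\alpha^\circ=\alpha[\rho,t-\rho]$.

A *switch* is a pair $(\alpha,\beta)$ of $E$-arcs with the same endpoints $x,y$ and lengths $t,t'\ge2\rho+w/2$, such that the signed angles $\sigma_1,\sigma_2$ from the directions of $\alpha$ to those of $\beta$ both lie in $[\sigma/2,3\sigma]$.

Choose lifts $\tilde\alpha=[\tilde x,\tilde y]$ and $\tilde\beta=[\tilde x,c^{-1}\tilde y]$, with $c\in\pi_1X$. Let $\ell$ be the translation length of $c$. Let $A$ be its oriented axis, parametrized so that $A(0)$ is the foot of the perpendicular from $\tilde x$. Let $A(s)$ be the foot from $\tilde y$, and let $\rho_1,\rho_2$ be the lengths of these perpendiculars. We call $s$ the *offset*.

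**Lemma 5.1.** *The points $\tilde x$ and $\tilde y$ lie on the right and left of $A$, respectively. We have*
$$\rho_i=\rho+O(1),\qquad s=t-2\rho+O(1),\qquad\ell-s=t'-2\rho+O(1).$$
*The cores $\tilde\alpha^\circ$ and $\tilde\beta^\circ$ are at Hausdorff distance $O(1)$ from $A[0,s]$ and $A[s-\ell,0]$.*

*Proof.* Write $c$ as a product of two translations and two rotations. Taking the trace gives
$$\cosh\tfrac\ell2=\Big|\cos\tfrac{\sigma_1}2\cos\tfrac{\sigma_2}2\cosh\tfrac{t-t'}2\pm\sin\tfrac{\sigma_1}2\sin\tfrac{\sigma_2}2\cosh\tfrac{t+t'}2\Big|.$$
The second term dominates, so $\ell=t+t'-4\rho+O(1)$.

By the law of cosines, $c$ moves each of $\tilde x,\tilde y$ by $t+t'-2\rho+O(1)$. A point at distance $\rho_i$ from $A$ is moved by the distance $d$ with $\sinh(d/2)=\cosh\rho_i\sinh(\ell/2)$. Hence $\rho_i=\rho+O(1)$.

In Fermi coordinates, $\cosh t=\cosh\rho_1\cosh\rho_2\cosh s\pm\sinh\rho_1\sinh\rho_2$. Thus $|s|$ is large and
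$$t=|s|+\log(\cosh\rho_1\cosh\rho_2)+O(e^{-|s|}).\tag{5.2}$$
The same holds for $t'$ and $\ell-s$. So $|s|$ and $|\ell-s|$ are both large, with sum $\ell+O(1)$. This forces $0<s<\ell$.

The half-plane beyond the perpendicular at $A(s)$ is at distance $\rho+s+O(1)$ from $\tilde x$. Therefore
$$\text{at $\tilde x$, the arc $\tilde\alpha$ points within $O(\sigma e^{-s})$ of $A(+\infty)$.}\tag{5.3}$$
Similarly, $\tilde\beta$ points within $O(\sigma e^{-(\ell-s)})$ of $A(-\infty)$. At $\tilde y$, the reverses of $\tilde\alpha$ and $c\tilde\beta$ point towards $A(-\infty)$ and $A(+\infty)$, with the same errors. The axis subtends an angle $\asymp\sigma$ from both points, so the signs of $\sigma_1,\sigma_2$ determine the sides as stated.

Each arc makes an angle $O(e^{-\rho})$ with the perpendicular at each end. So the endpoints of its core are within $O(1)$ of the feet. Convexity of the distance function gives the last claim. ∎

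### 5.3 Twisting

A tuple of $k\le H^3$ switches $(\alpha_j,\beta_j)$ is *admissible* if the following hold.

* **(A1)** If $h\in\pi_1X$ and $d(hA_i,A_j)\le4w$, then $i=j$ and $h\in\langle c_j\rangle$.
* **(A2)** If $A_j$ meets the cell of a lift $\tilde p$ of a marked point, then $\tilde p\in\langle c_j\rangle\{\tilde x_j,\tilde y_j\}$.

Here $\tilde x_j,\tilde y_j$ denote the endpoints of $\tilde\alpha_j$.

By (A1), the axes project to a tuple $\Gamma=(\gamma_j)$ of disjoint simple closed geodesics with disjoint collars of half-width $2w$. By (A2), every marked point is at distance at least $\rho-O(1)$ from $\Gamma$. It follows that the perpendiculars meet $\Gamma$ only at their feet.

Let $X'=\operatorname{tw}_\Gamma^\tau X$. We identify $X\setminus\Gamma$ with $X'\setminus\Gamma$, which carries the marked points and the perpendiculars to $X'$. Define the arc $\alpha'_j$ on $X'$ by straightening the path that follows the first perpendicular, runs along $\gamma_j$ for signed distance $s_j+\tau$, and follows the second perpendicular. Define $\beta_j'$ in the same way with $s_j+\tau-\ell_j$. We always assume
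$$t_j,\ t_j+\tau\in[L-w,T+L],\qquad t_j',\ t_j'-\tau\in[T,2T+1].$$
Then $\Gamma$ has total length $O(H^5)$.

**Lemma 5.2.** *(a) $X'$ lies in $\mathcal G'=\mathcal G(\kappa/2,Q')$, where $Q'=g^{o(1)}$ depends only on $Q$ and $\eta$, and $Q'\ge Q$.*

*(b) The marked points remain tame and pairwise more than $r$ apart. The sets $U_{x_i}$ and the numbers $W(x_i)$ do not change.*

*(c) The lengths of $\alpha_j'$ and $\beta_j'$ are $t_j+\tau+O(e^{-w})$ and $t_j'-\tau+O(e^{-w})$. Their directions differ from those of $\alpha_j$ and $\beta_j$ by $O(\sigma e^{-w})$. Both $\alpha_j$ and $\alpha_j'$ cross $\gamma_j$.*

*(d) A connection on $X'$ that meets $\Gamma$ does so exactly once, and it is one of the $\alpha'_j$.*

*Proof.* (a) For (G1) we use IMS localization. Let $\chi_1=\cos(\pi d(\cdot,\Gamma)/2w)$ within distance $w$ of $\Gamma$, and $\chi_1=0$ elsewhere. Put $\chi_2=(1-\chi_1^2)^{1/2}$. For smooth $f$ on $X'$ with $\int f=0$ and $\|f\|_2=1$,
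$$\|\nabla f\|_2^2\ge\|\nabla(\chi_1f)\|_2^2+\|\nabla(\chi_2f)\|_2^2-(\pi/2w)^2 .$$
The first term is at least $\frac14\|\chi_1f\|_2^2$, because the spectrum of a complete hyperbolic cylinder starts at $1/4$.

The function $\chi_2f$ vanishes on $\Gamma$, so it is also a Lipschitz function on $X$. Its integral equals $-\int(1-\chi_2)f$, whose square is $O(H^5e^w)=o(V)$. So the second term is at least $\kappa\|\chi_2f\|_2^2-o(1)$. Hence $\lambda_1(X')\ge\kappa-o(1)$.

For (G2), move the two endpoints slightly off $\Gamma$. By (A1), $\Gamma$ cuts an arc of length at most $H+1$ into at most $1/\eta$ pieces. Slide the crossing points along $\Gamma$ to a fixed $1$-dense set of $O(H^5)$ points. Each piece becomes a path of length $H+O(1)$ in the cut surface, which is $\pi_1$-injective in $X$. By (3.1) it has $O(Q)$ possible homotopy classes, given its endpoints. So $Q'=(CH^5Q)^{1/\eta}$ suffices.

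For (G3), the thin part and its covering balls are unchanged at distance greater than $H/100+3$ from $\Gamma$. The rest of $X'$ is covered by $O(H^5g^{1/100})$ unit balls.

(b) Paths of length at most $r$ from the marked points miss $\Gamma$. The cut surface is $\pi_1$-injective in both $X$ and $X'$.

(c) The twist preserves $\ell_j$ and the lengths and directions of the perpendiculars. It therefore preserves the directions towards the ends of the axis. It replaces the offset $s_j$ by $s_j+\tau$. Apply (5.2), (5.3) and their analogues before and after the twist. In both cases the offset and its complement to $\ell_j$ are at least $w-O(1)$. The arcs cross $\gamma_j$ because their lifted endpoints lie on opposite sides of the axis.

(d) An $E$-arc that meets $\Gamma$ twice has length at least $2\rho+4w-O(1)>L$. So the connection crosses a single $\gamma_j$, once. Each of its two pieces has length at most $L-\rho+O(1)<R_0$.

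Regard each piece as an arc of $X$ from a marked point $p$ to $\gamma_j$. Its direction lies in $U_p$, so its lift ending on $A_j$ lies in a cell $D(\tilde p)$. By (A2), $\tilde p\in\langle c_j\rangle\{\tilde x_j,\tilde y_j\}$. The complementary regions of the lifts of $\Gamma$ are convex. So in the cut surface, the piece is homotopic to one of the two perpendiculars followed by a segment of $\gamma_j$.

The two pieces arrive on opposite sides of $\gamma_j$, so they use different perpendiculars. The connection is therefore the arc with offset $s_j+\tau+m\ell_j$ for some $m\in\mathbb Z$. If $m\ne0$, its length is at least $\ell_j-s_j-\tau>L$. So $m=0$. ∎

Let $\mu_n$ be the law of a Weil–Petersson surface with $n$ independent uniform points. A *weight* is a nonnegative Borel function of $(W(x_1),\dots,W(x_n))$.

**Lemma 5.3 (double counting).** *Fix $k$ and $\tau$. Let $\mathcal A,\mathcal B$ be Borel sets of marked surfaces. Suppose each $(X,\mathbf x)\in\mathcal A$ carries a Borel family of at least $N(X,\mathbf x)$ admissible $k$-tuples. Suppose that twisting any of them gives a point $(X',\mathbf x)\in\mathcal B$, and that $(\alpha_j',\beta_j')_j$ belongs to a Borel family of at most $N'(X',\mathbf x)$ tuples determined by $(X',\mathbf x)$. Then for every weight $f$,*
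$$\int_{\mathcal A}fN\,d\mu_n\le\int_{\mathcal B}fN'\,d\mu_n .$$

*Proof.* Let $F(X,\Gamma)$ be the integral over $\mathbf x$ of $f\mathbf 1_{\mathcal A}$ times the number of tuples in the first family with multicurve $\Gamma$. Define $F'$ in the same way from $\mathcal B$ and the second family.

The pair $(\alpha_j',\beta_j')$ determines $\gamma_j$, the perpendiculars and the offset. So it determines $(\alpha_j,\beta_j)$. The identification of $X\setminus\Gamma$ with $X'\setminus\Gamma$ preserves area, and $f$ is unchanged by Lemma 5.2(b). Hence $F(X,\Gamma)\le F'(\operatorname{tw}^\tau_\Gamma X,\Gamma)$. Sum over $\Gamma$ and apply (I1). ∎

## 6. Most switches are admissible

A tuple of $E$-arcs $\alpha_1,\dots,\alpha_k$ with lengths in $[L-w,T+L]$ is *clean* if the following hold.

* **(C1)** If $d(h\tilde\alpha_i^\circ,\tilde\alpha_j^\circ)\le30w$, then $i=j$ and $h=1$.
* **(C2)** If $\tilde p$ is a lift of a marked point and $d(\tilde\alpha_j^\circ,D(\tilde p))\le30w$, then $\tilde p$ is an endpoint of $\tilde\alpha_j$.
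* **(C3)** Every core is at distance at least $H/4$ from $\operatorname{Th}X$.

Let $S_0\in\{T,2T\}$. A *companion of $\alpha$ at level $S_0$* is an arc $\beta$ with the same endpoints, with length in $[S_0,S_0+1]$ and with $\sigma_1,\sigma_2\in[\sigma,2\sigma]$. For a *loose companion*, enlarge the length interval by $\delta$ and the angle intervals by $\delta\sigma$ at each end. By Lemma 4.1, every arc has
$$(1+O(\delta))Be^{S_0},\qquad B=\frac{(e-1)\sigma^2}{4\pi V}\ge g^{-3},\tag{6.1}$$
companions. The same estimate holds for loose companions.

**Lemma 6.1.** *Given a clean tuple of $k\le H^3$ arcs, choose companions $\beta_j$ at level $S_0$ independently and uniformly. With probability $1-o(1)$, the switches $(\alpha_j,\beta_j)$ are admissible.*

*Proof.* By (6.1), each $\beta_j$ is $\rho$-spread. For $\beta_j$ and for its reverse, the point $z$ of Lemma 4.3 is within $O(1)$ of an endpoint of $\alpha_j^\circ$. By (C2), these endpoints are at distance at least $\rho$ in $X$ from every marked point.

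Call a point of $\beta_j^\circ$ *deep* if it is at least $10w$ along the core from both ends. The following hold with probability $1-o(1)$.

1. *No deep point is within $\rho+4w$ of a marked point.* By Lemma 4.3(b) with $v=10w$, the failure probability is $\lessapprox e^{-3w}+e^{\rho+4w}/g$.
2. *No $\beta_j^\circ$ meets $\operatorname{Th}X$.* By (G3), (C3) and Lemma 4.3(b) with $v=0$, the failure probability is $\lessapprox g^{1/20}g^{-1/8}$.
3. *If a deep point of $\beta_j^\circ$ is within $5w$ of a point of any of the $2k$ cores, then that point lies on $\beta_j^\circ$, less than $10w$ away along it.* For the other cores, condition on them, cover them by $O(kT)$ unit balls and use Lemma 4.3(b). For $\beta_j^\circ$ itself, use Lemma 4.3(c). The failure probability is $\lessapprox e^{-5w/2}$.

Assume 1–3. By Lemma 5.1, every point of $A_j$ is within $O(1)$ of $\langle c_j\rangle(\tilde\alpha_j^\circ\cup\tilde\beta_j^\circ)$. Every point of this set that is not a deep point is within $10w+O(1)$ of $\langle c_j\rangle\tilde\alpha_j^\circ$.

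Suppose $A_j$ meets $D(\tilde p)$. By 1, the nearby core point is not deep. So (C2) gives (A2).

Suppose $d(hA_i,A_j)\le4w$. Then there are core points $q$ near $A_i$ and $q'$ near $A_j$ with $d(hq,q')\le5w$. We may multiply $h$ on the left by powers of $c_j$ and on the right by powers of $c_i$.

If neither point is deep, we can arrange that $d(h\tilde\alpha_i^\circ,\tilde\alpha_j^\circ)\le25w+O(1)$. Then (C1) gives $i=j$ and $h=1$.

If one point is deep, then 3 gives $i=j$, and we can take $q,q'\in\tilde\beta_j^\circ$ with $d(q,q')<10w$. Then $d(q,hq)<15w$, and 2 gives $h=1$. This proves (A1). ∎

We now find clean tuples. Call a direction $\theta$ at a marked point $x$ *free* if the segment $\exp_{\tilde x}([\rho,3T]\theta)$ has two properties:

* it stays more than $31w$ from $D(\tilde p)$, for every lift $\tilde p\ne\tilde x$ of a marked point;
* its projection stays more than $H/4+1$ from $\operatorname{Th}X$.

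**Lemma 6.2.** *In any configuration, the directions within $\sigma$ of $U_x$ that are not free have measure $\lessapprox e^{-w}$.*

*Proof.* Apply Lemma 4.2 with $a=0$ at times $b\in[\rho,3T]$ with unit spacing. By (G3), the thin part contributes
$$\lessapprox g^{1/20}\big(e^{(H/4-\rho)/2}+g^{-3/4}\big)\le e^{-w}.$$
For lifts with $d(\tilde p,\tilde x)>r$, use $D(\tilde p)\subset B(\tilde p,R_0)$ and take $R=\rho+34w+1$. These lifts contribute $\lessapprox e^{(34w-r)/2}+e^{\rho+34w}/g\lessapprox e^{-3w}$.

The remaining $\tilde p$ are at most $Q$ lifts of $x$. Fix one, at distance $d\le r$ from $\tilde x$. Its cell lies in the half-plane of points at least as close to $\tilde p$ as to $\tilde x$. Seen from $\tilde x$, this half-plane is an interval of directions of half-width $\arccos\tanh(d/2)$. The set $U_x$ misses the concentric interval of half-width $\arccos(\tanh(d/2)/\tanh R_0)$, which is smaller by only $O(e^{-R_0})$.

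If the segment passes within $31w$ of the half-plane, then $\theta$ is within $O(e^{31w-\rho})$ of the first interval. If $\theta$ is also within $\sigma$ of $U_x$, it lies in a set of measure $O(e^{31w-\rho})$. ∎

A *long arc* is an $E$-arc with length in $[T+L-w,\,T+L-\delta]$ whose directions are at distance at least $\sigma$ from the complements of the corresponding sets $U_{x_i}$. By Lemma 4.1 and (5.1), the number of long arcs of type $(i,j)$ is $(1+O(\delta))\lambda W(x_i)W(x_j)e^T$. So the total number is
$$(1+O(\delta))\Lambda e^T.\tag{6.2}$$
The same estimate holds for *loose long arcs*. These are the $E$-arcs with length in $[T+L-w-\delta,\,T+L+\delta]$ and directions within $\sigma$ of the sets $U_{x_i}$.

**Lemma 6.3.** *In any configuration, $k\le H^3$ independent uniform long arcs form a clean tuple with probability $1-o(1)$.*

*Proof.* Condition on their types. Each arc is then $0$-spread, with $S=T+L$.

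Suppose (C2) or (C3) fails within the first $0.7S$ units of an arc. Then no direction within $e^{-0.7S}$ of its initial direction is free. By Lemmas 4.3(a) and 6.2, this has probability $\lessapprox e^{-w}$. The same holds at the other end.

By Lemma 4.3(b), two different cores come within $30w$ with probability $\lessapprox e^{(30w-\rho)/2}$.

For a single core, apply Lemma 4.3(c) with $R=30w$ and $v=60w$. Except with probability $\lessapprox e^{-15w}$, any failure of (C1) involves two times less than $60w$ apart. It then gives an essential loop of length at most $90w<H/50$ at a core point, contrary to (C3). ∎

**Lemma 6.4.** *Let $X$ be good with all points tame, and let $x\in X$. For all $y$ outside a set of area $o(V)$, the following hold for the marked points $(x,y)$: we have $d(x,y)\ge L-w$, there are at most $H^3$ connections, and they form a clean tuple.*

*Proof.* For uniform $y$, the expected number of arcs from $x$ to $y$ with initial direction and length in a set $\mathcal S$ is
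$$V^{-1}\iint_{\mathcal S}\sinh t\,d\theta\,dt.\tag{6.3}$$
So there are on average at most $\lambda\le H^2$ arcs of length at most $L$, and at most $\lambda e^{-w}$ of length at most $L-w$. Markov's inequality gives the first two claims.

Fix $t\in[L-w,L]$. For $\theta\in U_x$, put $\tilde z=\exp_{\tilde x}(\rho\theta)$ and $\tilde y=\exp_{\tilde x}(t\theta)$. Call $\theta$ *bad* if it is not free for the single marked point $x$, or if $d(\tilde y,h\tilde z)\le\rho+35w$ for some $h\ne1$.

The bad directions have measure $\lessapprox e^{-w}$. Lemma 6.2 handles the first alternative. For the second, divide the circle into intervals of length $\asymp\sigma$, and consider one that contains a free direction $\theta_0$. The point $\tilde z_0=\exp_{\tilde x}(\rho\theta_0)$ is more than $H/50$ from $\mathcal O=\{h\tilde z_0:h\ne1\}$. By Lemma 4.2 with $a=\rho$ and $b=t$, the second alternative holds on a fraction $\lessapprox e^{(34w-H/50)/2}+e^{\rho+35w}/g\le e^{-w}$ of this interval.

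By (6.3), for $y$ outside a set of area $o(V)$ no connection has a bad direction. Freeness then gives (C3), and (C2) for the lifts of $x$. A core has length at most $2w$. If it is within $30w$ of $D(h\tilde y)$, then $d(\tilde z,h\tilde y)\le\rho+35w$, so $h=1$. This completes (C2).

Finally, the lifted core of a connection lies in the cells of both its endpoints. So by (C2), two lifted connections with cores within $30w$ have the same endpoints. This is (C1). ∎

## 7. The probability of being far apart

Let $\mathcal F(\mathcal G)$ be the set of configurations with $X\in\mathcal G$ and $d(x_i,x_j)>L$ for all $(i,j)\in E$. Note that $(1+O(\delta))^k=1+o(1)$ uniformly for $k\le H^3$.

**Proposition 7.1.** *For every class $\mathcal G=\mathcal G(\kappa,Q)$ and every weight $f$,*
$$\int_{\mathcal F(\mathcal G)}fe^\Lambda\,d\mu_n\le(1+o(1))\int f\,d\mu_n .$$

*Proof.* Let $\mathcal N_k$ be the set of configurations with surface in $\mathcal G'$ and exactly $k$ connections.

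Let $1\le k\le H^3$ and start in $\mathcal F(\mathcal G)$. Choose $k$ long arcs, and a companion at level $T$ for each. By (6.1), (6.2) and Lemmas 6.3 and 6.1, this gives at least $(1-o(1))(\Lambda Be^{2T})^k$ admissible tuples.

Twist by $\tau=-T$. By Lemma 5.2(b,c), each $\alpha_j'$ is a connection and crosses $\gamma_j$. By Lemma 5.2(d), these connections are distinct, and they are the only ones meeting $\Gamma$. A connection missing $\Gamma$ would be an $E$-arc of length at most $L$ on $X$, and there is none. So $(X',\mathbf x)\in\mathcal N_k$.

The new tuple consists of the $k$ connections in some order, each with a loose companion at level $2T$. By (6.1) for $\mathcal G'$, there are at most $(1+o(1))\,k!\,(Be^{2T})^k$ such tuples. Lemma 5.3 gives
$$\int_{\mathcal F(\mathcal G)}f\,\frac{\Lambda^k}{k!}\,d\mu_n\le(1+o(1))\int_{\mathcal N_k}f\,d\mu_n,$$
uniformly in $k$. This also holds for $k=0$.

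Now sum over $k\le H^3$. The sets $\mathcal N_k$ are disjoint. Since $\Lambda\le6H^2$, Markov's inequality gives $\sum_{k\le H^3}\Lambda^k/k!\ge(1-6/H)e^\Lambda$. ∎

Let $\mathcal G_0$ be the set of surfaces in $\mathcal G$ all of whose points are tame.

**Proposition 7.2.** *Let $n=2$. For every weight $f$ that depends only on $W(x_1)$,*
$$\int_{\mathcal F(\mathcal G')}fe^\Lambda\,d\mu_2\ge(1-o(1))\int_{\{X\in\mathcal G_0\}}f\,d\mu_1 .$$

*Proof.* Let $\mathcal C_k$ be the set of $(X,x_1,x_2)$ with $X\in\mathcal G_0$ that satisfy the conclusions of Lemma 6.4 and have exactly $k$ connections.

Let $1\le k\le H^3$ and start in $\mathcal C_k$. Order the connections as $\alpha_1,\dots,\alpha_k$, and choose companions at level $2T$. By (6.1) and Lemma 6.1, this gives at least $(1-o(1))\,k!\,(Be^{2T})^k$ admissible tuples.

Twist by $\tau=T$. We claim that $d_{X'}(x_1,x_2)>L$. Otherwise let $\zeta$ be a minimizing arc. Its length is at least $L-w$ if it misses $\Gamma$, and at least $2\rho-O(1)$ if it meets $\Gamma$. In both cases the length exceeds $R_0$, so $\zeta$ is a connection.

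If $\zeta$ misses $\Gamma$, it is a connection on $X$, but all of those cross $\Gamma$. If $\zeta$ meets $\Gamma$, it is some $\alpha_j'$ by Lemma 5.2(d), but these have length greater than $T$. This proves the claim, so $(X',\mathbf x)\in\mathcal F(\mathcal G')$.

The new tuple consists of loose long arcs with loose companions at level $T$. There are at most $(1+o(1))(\Lambda Be^{2T})^k$ such tuples. Lemma 5.3 gives
$$\int_{\mathcal C_k}f\,d\mu_2\le(1+o(1))\int_{\mathcal F(\mathcal G')}f\,\frac{\Lambda^k}{k!}\,d\mu_2 .$$
This also holds for $k=0$. Sum over $k\le H^3$ and apply Lemma 6.4. ∎

## 8. Proofs of the theorems

By Proposition 3.1, we can fix $\mathcal G$ so that $\mathbb P(\mathcal G_0)\to1$ for every allowed $\eta$. For $c>0$, let $L_c$ be the value of $L$ with $\lambda=cH$. Then
$$L_c=\log g+\log\log g+\log(4c)+o(1).$$

For lower bounds we use the function
$$F(x,y)=e^{\lambda W(x)W(y)}\,\mathbf 1\{(X,x,y)\in\mathcal F(\mathcal G')\}.$$
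Proposition 7.2, together with Proposition 7.1 for the class $\mathcal G'$, gives $\int F\,d\mu_2\to1$.

Consider a product of two values of $F$ on different pairs, involving three or four points that are pairwise more than $r$ apart. It equals $e^\Lambda\mathbf 1_{\mathcal F(\mathcal G')}$ for the corresponding set $E$. So Proposition 7.1 also bounds the integrals of these products.

**Step 1: the upper bound.** Fix $a,\varepsilon>0$ and $c>\max\{2,1/\omega(a)\}$. We claim that
$$\mathbb P(\operatorname{sys}X\ge2a,\ \operatorname{diam}X>L_c+2\varepsilon)\to0.\tag{8.1}$$

Choose $b$ so large that $c\,\omega(b)^2>2$ and $c\,\omega(a)\omega(b)>1$. Apply Proposition 7.1 with the weight $f=e^{-\Lambda}\mathbf 1\{\operatorname{inj}x_1,\operatorname{inj}x_2\ge a\}$. Split according to which points have injectivity radius at most $b$, and use (5.1). On the event $\{X\in\mathcal G_0,\ \operatorname{sys}X\ge2a\}$, the expected measure of $\{(x,y)\in X^2:d(x,y)>L_c\}$ is at most
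$$(1+o(1))\Big(V^2g^{-c\omega(b)^2}+2V\,\mathbb E[\mathcal V_b]\,g^{-c\omega(a)\omega(b)}+\mathbb E[\mathcal V_b^2]\,g^{-c\omega(a)^2}\Big).$$
This tends to zero by Proposition 3.1(c).

On the event in (8.1), this set of pairs contains a product of two $\varepsilon$-balls. Its measure is then bounded below in terms of $a$ and $\varepsilon$. Markov's inequality proves (8.1).

**Step 2: pairs of ordinary points.** Fix $c<2$. We claim that
$$\mathbb P(\operatorname{diam}X>L_c)\to1.\tag{8.2}$$

Choose $\varepsilon>0$ with $c<2-2\varepsilon$, and then $\eta$ with $40\eta<\varepsilon$. Sample $M=\lceil g^{1-\varepsilon}\rceil$ independent uniform points $p_i$. Call a sample point *isolated* if no other lies within distance $r$. Put
$$Z=\binom M2^{-1}\sum_{i<j}F(p_i,p_j)\,\mathbf 1\{p_i,p_j\text{ isolated}\}.$$
Since $Me^r/V\to0$, we have $\mathbb EZ\to1$.

In $\mathbb EZ^2$, the diagonal terms contribute $O(M^{-2}g^c)=o(1)$, because $F\le g^c$. In every other term, isolation makes the points pairwise more than $r$ apart, so the expectation of the term is at most $1+o(1)$. Thus $\mathbb EZ^2\le1+o(1)$, and $Z>0$ whp. This proves (8.2).

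**Step 3: one prescribed point.** Fix $a\in(0,\infty]$ and $c<1/\omega(a)$, where $\omega(\infty)=1$. Choose $\eta$ with $40\eta<1-c\,\omega(a)$.

If $a<\infty$, let $\nu$ be $V\mu_1$ restricted to $\{\operatorname{inj}x\le a\}$. If $a=\infty$, let $\nu=\mu_1$. By Proposition 3.1(c) and Cauchy–Schwarz, the total mass $|\nu|$ is bounded and $\nu(X\notin\mathcal G_0)\to0$. We claim that
$$\nu\big(\max_yd(x,y)\le L_c\big)\to0.\tag{8.3}$$

Put $Z(X,x)=V^{-1}\int F(x,y)\,dy$. Propositions 7.1 and 7.2 give $\int Z\,d\nu=|\nu|+o(1)$.

Write $Z^2$ as an integral over $(y,y')$. By Proposition 7.1 with $n=3$, the region $d(y,y')>r$ contributes at most $|\nu|+o(1)$ to $\int Z^2d\nu$. By (5.1), $F\le2g^{c\omega(a)}$ on the support of $\nu$. So the region $d(y,y')\le r$ contributes $O(g^{c\omega(a)}e^r/V)=o(1)$. Hence $\int(Z-1)^2d\nu\to0$, which proves (8.3).

Now let $0<a_0<a_1<a<\infty$. The injectivity radius is $1$-Lipschitz. So $\mathcal V_a$ is bounded below by a positive constant when $\operatorname{sys}X/2\in[a_0,a_1]$. Therefore (8.3) gives
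$$\mathbb P\big(\operatorname{sys}X/2\in[a_0,a_1],\ \operatorname{diam}X\le L_c\big)\to0.\tag{8.4}$$
Since $a$ can be taken close to $a_1$, this holds for every $c<1/\omega(a_1)$.

**Proof of Theorem A.** The function $\Phi(a)=\log\max\{8,4/\omega(a)\}$ is continuous and nonincreasing. Fix $0<a_0<a_1$ and $\varepsilon>0$. By (8.1), (8.2) and (8.4), outside an event of probability $o(1)$, the condition $\operatorname{sys}X/2\in[a_0,a_1]$ implies
$$\Phi(a_1)-\varepsilon\le\operatorname{diam}X-\log g-\log\log g\le\Phi(a_0)+\varepsilon .$$
By (I3), the systole is tight in $(0,\infty)$. Covering a large compact interval by finitely many short intervals $[a_0,a_1]$ proves the convergence in probability.

For $s>\log8$, the inequality $\Phi(\operatorname{sys}X/2)\le s$ is equivalent to $\operatorname{sys}X\ge\ell(s)$. So the limit law follows from (I3). ∎

**Proof of Corollary B.** By (I3), the event $\operatorname{sys}X\ge2\operatorname{arcsinh}1$ has positive limiting probability. On this event $\Phi(\operatorname{sys}X/2)=\log8$. Apply Theorem A. ∎

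**Proof of Theorem C.** (i) Take $L=\log g+s$. Then $\lambda\to e^s/4$ and $F$ is bounded. Put $Z=V^{-2}\iint F$, so that $\mathbb EZ\to1$. The quadruples with two points within distance $r$ have $\mu_4$-measure $o(1)$. So Proposition 7.1 gives $\mathbb EZ^2\le1+o(1)$, and $Z\to1$ in probability.

Since $W=1$ outside $\operatorname{Th}X$, property (G3) shows that $F=e^\lambda\mathbf 1\{d(x,y)>L\}$ outside a set of $\mu_2$-measure $o(1)$. This proves (i).

(ii) The lower bound is (8.3) with $a=\infty$.

For the upper bound, fix $c>1$ and $a,\varepsilon>0$, and choose $b$ with $c\,\omega(b)^2>1$. By Proposition 3.1(c), a uniform point $x$ has $\operatorname{inj}x>b$ whp. Argue as in Step 1. On the event $\{X\in\mathcal G_0,\ \operatorname{sys}X\ge2a,\ \operatorname{inj}x>b\}$, the expected area of $\{y:d(x,y)>L_c\}$ is at most
$$(1+o(1))\big(Vg^{-c\omega(b)^2}+\mathbb E[\mathcal V_b]\,g^{-c\omega(a)\omega(b)}\big)\to0 .$$
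If $\max_yd(x,y)>L_c+\varepsilon$, this set contains an $\varepsilon$-ball. Apply Markov's inequality, and then let $a\to0$ using (I3). ∎
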